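\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\sqrt{-1}\partial\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\om}{\omega_{\mathrm{mod}}}

\begin{document}

\title[The K\"ahler-Ricci flow near singular fibers]{Curvature of the long-time K\"ahler-Ricci flow near singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

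\begin{abstract}
On a compact K\"ahler manifold of dimension $n\ge3$ with semi-ample canonical line bundle and Kodaira dimension one, we determine the curvature behavior of the normalized K\"ahler-Ricci flow near singular fibers with isolated conical singularities, such as nodes. The Ricci curvature stays bounded. The Riemann curvature grows exactly like $e^{\frac{n-1}{n-\alpha}t}$, where $\alpha$ is the minimal exponent of the singular fiber. The singularity is modelled on a complete Calabi-Yau metric on $\mathbb C^n$.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the way in which the singular fibers of the semi-ample fibration govern the curvature of a long time solution to the K\"ahler-Ricci flow.

Let $X$ be an $n$-dimensional compact K\"ahler manifold with semi-ample canonical line bundle. For every K\"ahler metric $\omega_0$, the solution $\omega=\omega(t)$ to
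\begin{equation}\label{krf}
\partial_t\omega=-Ric(\omega)-\omega,\qquad\omega(0)=\omega_0,
\end{equation}
exists for all time \cite{C,Ts,TZ}. In Hamilton's terminology \cite{Ha} it is of type III if its curvature is uniformly bounded, and of type IIb otherwise. Let
$$f:X\to X_{can}$$
be the semi-ample fibration, and let $V\subset X_{can}$ consist of the singular points of $X_{can}$ and the critical values of $f$.

The singularity type was studied in \cite{ToZ,Z1,Z2,WZ}, and for projective $X$ it is now completely classified \cite{Z3}. Type III is exceptional: the flow is of type IIb as soon as the smooth fibers are not finite quotients of tori, or some fiber contains a rational curve \cite{ToZ}. Away from $f^{-1}(V)$ such a solution is well understood. There it converges smoothly and has bounded Ricci curvature, by Hein, Lee and Tosatti \cite{HLT} (see also \cite{Ko}). Across $f^{-1}(V)$ one knows that the scalar curvature is bounded \cite{ST16} and that the flow converges in the Gromov-Hausdorff topology \cite{LTZ}. In Kodaira dimension one, Y.S. Zhang \cite{Z2} related the singularity type to the characteristic indexes of the singular fibers, and asked whether the speed of the blowup can be estimated from them \cite[Remark 2.3(iv)]{Z2}. This leads to the following problem.

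\begin{prob}\label{prob}
Determine the speed and the model of a type IIb singularity in terms of the singular fibers. Does the Ricci curvature stay bounded while the singularity forms?
\end{prob}

We solve Problem \ref{prob} in Kodaira dimension one and in every dimension $n\ge3$, for \emph{conical} singular fibers (Definition \ref{conical}). Roughly speaking, near each critical point on such a fiber $f$ is a weighted homogeneous polynomial $P$, and the singular Ricci-flat metric of the fiber is asymptotic to a cone metric on $\mathcal C=\{P=0\}$. The critical points on one fiber are required to have the same minimal exponent $\alpha$, which is the sum of the weights divided by the degree of $P$. Our main result is the following.

\begin{thm}\label{main}
Assume $n\ge3$, $kod(X)=1$, $V\neq\emptyset$, and that every singular fiber is conical with respect to $[\omega_0]$. Let $\alpha$ be the largest of their minimal exponents. Then there is a constant $C$ such that, for all $t\ge0$,
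$$\sup_X|Ric(\omega(t))|_{\omega(t)}\le C$$
and
$$C^{-1}e^{\frac{n-1}{n-\alpha}t}\le\sup_X|Rm(\omega(t))|_{\omega(t)}\le Ce^{\frac{n-1}{n-\alpha}t}.$$
At each critical point of $f$, the suitably rescaled metrics subconverge smoothly to a complete non-flat Calabi-Yau metric on $\mathbb C^n$ with tangent cone $\mathbb C\times\mathcal C$ at infinity.
\end{thm}

The hypothesis is satisfied by the simplest singular fibers.

\begin{prop}\label{examples}
A singular fiber $X_0$ is conical in each of the following cases.
\begin{itemize}
\item[(1)] $n=3$, the class $[\omega_0]$ is arbitrary, and the singularities of $X_0$ are rational double points with a common Coxeter number $h$. Then $\frac{n-1}{n-\alpha}=\frac{2h}{2h-1}$.
\item[(2)] $n\ge4$, $X$ is projective, $[\omega_0]$ agrees on $X_0$ with a positive multiple of an ample class of $X$, and the singularities of $X_0$ are cones over smooth K\"ahler-Einstein hypersurfaces in $\mathbb{CP}^{n-1}$ of a common degree $k$, $2\le k\le n-1$. Then $\frac{n-1}{n-\alpha}=\frac{k(n-1)}{n(k-1)}$.
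\end{itemize}
\end{prop}

For example, let $X$ be a general hypersurface of bidegree $(n+1,l)$ in $\mathbb{CP}^n\times\mathbb{CP}^1$, with $l\ge3$. Its singular fibers are nodal, and $H^2(X,\mathbb R)$ is spanned by the two hyperplane classes. Hence \emph{every} solution of \eqref{krf} on $X$ has bounded Ricci curvature and satisfies
$$\sup_X|Rm|\approx e^{(2-\frac2n)t}.$$
At a node the singularity model is the metric on $\mathbb C^n$ found by Y. Li \cite{Li1}, Conlon-Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sz1}. Indeed, by \cite[Theorem 1]{Sz2} this is, up to scaling and biholomorphism, the only complete Calabi-Yau metric on $\mathbb C^n$ with tangent cone $\mathbb C\times A_1$.

The closest earlier work is that of Y. Li \cite{Li2}. He described by gluing the collapsing Ricci-flat metrics on a Calabi-Yau threefold with a Lefschetz K3 fibration, and found his metric on $\mathbb C^3$ at the nodes. We use his geometric picture. A flow starting from an arbitrary metric needs a priori estimates, however, and our proof uses neither gluing nor the existence of the model. Explicit barriers determine the K\"ahler potential up to the square of the smallest length scale. At this accuracy the Schwarz lemma controls the metric. The Ricci bound then follows from a duality argument with the conjugate heat kernel and Perelman's entropy.

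In Section \ref{pf} we prove a stronger local result, Theorem \ref{local}, which puts no condition on the other singular fibers.

\section{Proofs}\label{pf}
\subsection{Definitions and the local theorem}
Put $m=n-1\ge2$. Let $s$ be a coordinate on $X_{can}$ centered at a point of $V$, regarded also as a function on $X$. Write $X_s$ for the fibers, $\Sigma$ for the critical set of $f$ in $X_0$, and $|ds|^2$ for the form $\sqrt{-1}ds\wedge d\bar s$.

\begin{defn}\label{conical}
The fiber $X_0$ is \emph{conical of degree $d$} with respect to $[\omega_0]$ if $\Sigma$ is finite, there is a bounded function $\rho_0$ on $X_0$ such that $\omega_0+\dd\rho_0$ is a smooth Ricci-flat K\"ahler metric on $X_0\setminus\Sigma$, and each point of $\Sigma$ is the center of holomorphic coordinates $z$ on $X$ with the following properties.
\begin{itemize}
\item[(a)] $s=P(z)$, where $P\circ\delta_\lambda=\lambda^dP$ for the dilations $\delta_\lambda z=(\lambda^{w_i}z_i)_i$, with $w_i>1$ and $\sum w_i=d+m$.
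\item[(b)] $\mathcal C=\{P=0\}$ carries a Ricci-flat K\"ahler cone metric $\omega_{\mathcal C}=\dd r_{\mathcal C}^2$ with $r_{\mathcal C}\circ\delta_\lambda=\lambda r_{\mathcal C}$.
\item[(c)] For some local potential $\phi_0$ of $\omega_0$ and some $\nu>0$, we have $|\nabla^j(\phi_0+\rho_0-r_{\mathcal C}^2)|=O(r_{\mathcal C}^{2+\nu-j})$ on $\mathcal C$ for all $j$.
\end{itemize}
\end{defn}

Since $P$ has no linear term, $d>2$. The minimal exponent is $\alpha=\sum w_i/d$, so that
$$\frac{n-1}{n-\alpha}=\frac d{d-1}.$$

Let $D=\{|s|\le s_0\}$ be a small disc and $U=f^{-1}(D)$. Near a point of $\Sigma$ define $R(z)$ by $\sum|z_i|^2R^{-2w_i}=1$. Then $R\circ\delta_\lambda=\lambda R$, and $\gamma=\dd R^2$ is the K\"ahler cone metric over a weighted Sasakian sphere. In particular $\log R$ is plurisubharmonic, with complex Hessian of rank $m$, and $\dd R^p\ge c_pR^{p-2}\gamma$ for $p>0$. Fix a small $R_1$ and put $\cN=\{R<R_1\}$. Extend $R$ and $\gamma$ from a neighborhood of $\overline{\cN}$ to $U\setminus\Sigma$, as a function and a Hermitian metric, with $R_1\le R\le\frac12$ outside $\cN$. Set
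$$\e=e^{-t/2},\qquad R_t=\e^{\frac1{d-1}},\qquad r_t=\e R_t=R_t^d,\qquad R_*=R_t\,\vartheta_0(R/R_t),$$
where $\vartheta_0$ is smooth and nondecreasing, equals $1$ on $[0,1]$, and is the identity on $[2,\infty)$. Let $\gamma_t$ be the Hermitian metric $\sum R_*^{2-2w_i}|dz_i|^2$ on $\cN$, patched with $\omega_0$ by a fixed partition of unity. Our model is
$$\om=|ds|^2+\e^2\gamma_t.$$

\begin{thm}\label{local}
Assume $n\ge3$, $kod(X)=1$, and that $X_0$ is conical of degree $d$. For small $s_0$ there is $C$ such that the following hold on $U$ for all large $t$.
\begin{itemize}
\item[(1)] $C^{-1}\om\le\omega\le C\om$.
\item[(2)] $|Rm|\le C(\e R_*)^{-2}$ and $\sup_U|Rm|\ge C^{-1}r_t^{-2}$.
\item[(3)] $|Ric|\le C$.
\item[(4)] At a point of $\Sigma$, for any $t_i\to\infty$, a subsequence of $r_{t_i}^{-2}\delta_{R_{t_i}}^*\omega(t_i)$ converges in $C^\infty_{loc}(\mathbb C^n)$ to a complete non-flat Calabi-Yau metric with tangent cone $\mathbb C\times\mathcal C$ at infinity.
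\end{itemize}
\end{thm}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the point and of $t$, and $A\approx B$ if also $B\lesssim A$. We write $\Delta=\tr_\omega\dd$, and $Scal=\tr_\omega Ric$. Absorbing a local potential on $X_{can}$ into the usual potential of the flow, we have on $U$
\begin{equation}\label{ma}
\omega=\e^2\omega_0+\dd\vp,\qquad\dot\vp+\vp=\log\frac{\omega^n}{\e^{2m}\Omega},
\end{equation}
where $\Omega$ is a volume form with $\dd\log\Omega=0$. Consequently
\begin{equation}\label{ric}
\dd(\dot\vp+\vp)=-Ric,\qquad\partial_t(\dot\vp+\vp)=-Scal-1.
\end{equation}
Write $\Omega=n|ds|^2\wedge\Omega_s$. For $s\ne0$ let $\omega_s\in[\omega_0|_{X_s}]$ be the Ricci-flat metric, and define $h(s)$ by $\Omega_s=h(s)\omega_s^m$. Let $\Delta_s$ be the Laplacian of $\omega_s$, and $\av{\cdot}$ the average over $(X_s,\omega_s)$.

We will use the following known results.
\begin{itemize}
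\item[(K1)] $\vp$ and $\dot\vp$ are bounded on $U$, and $Scal$ is bounded on $X$ \cite{ST16}.
\item[(K2)] On compact sets away from $f^{-1}(V)$ the following hold. First, $\omega\approx|ds|^2+\e^2\omega_0$ \cite{FZ}. Second, $\dot\vp\to0$ and $\vp\to\vp_\infty$ uniformly, where $\vp_\infty$ is a bounded function on $D$ with $(\vp_\infty)_{s\bar s}=he^{\vp_\infty}$ \cite{ST12,TWY}. Third, $Scal\to-1$ uniformly \cite{J}. Finally, $\omega$ is bounded in every $C^k(\omega_0)$ and $|Ric|_\omega$ is bounded \cite{HLT}.
\item[(K3)] A K\"ahler-Ricci flow which is uniformly equivalent to the Euclidean metric on a unit parabolic cylinder has interior derivative bounds of all orders \cite{SW}.
\end{itemize}

\subsection{The Ricci-flat metrics on the fibers}
Put $\sigma=|s|^{1/d}$, so that $\sigma\lesssim R$. Since $dP\ne0$ on $\{R=1\}$, we can dilate a finite atlas along this sphere. Around each $p\in U\setminus\Sigma$, with $R_0=R(p)$, we obtain holomorphic coordinates $(R_0^{-d}s,\zeta_1,\dots,\zeta_m)$ on a polydisc of fixed size. In them $R\approx R_0$, and $R_0^{-2}\gamma$ is uniformly equivalent to the Euclidean metric with all derivatives bounded. We call these \emph{standard charts}. In a standard chart $\Omega_s$ has density $\approx R^{2m}$. Covering the dyadic shells by such charts, we see that $(X_s,\gamma)$ has bounded diameter and that $\mathrm{Vol}(X_s\cap\{R\le\lambda\})\lesssim\lambda^{2m}$.

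For a weight $\mathsf w$, write $F\in\cS(\mathsf w)$ if $|\partial_s^j\partial_\zeta^\beta F|\lesssim R^{-jd}\mathsf w$ in the standard charts for all $j,\beta$. Write $F\in\cS^*(\mathsf w)$ if $|\partial_s^j\partial_\zeta^\beta F|\lesssim|s|^{-j}\mathsf w$ for $s\neq0$. Conjugate derivatives are included in both cases. Note that $R^{-d}=|s|^{-1}(\sigma/R)^d$, so $\cS(\mathsf w)\subset\cS^*(\mathsf w)$.

\begin{lem}\label{fiber}
For small $s_0$ there is a bounded smooth function $\rho$ on $U\setminus X_0$ such that
$$\omega_0+\dd\rho=\omega^v+c\,|ds|^2.$$
Here $\omega^v$ restricts to $\omega_s$ on $X_s$ and has kernel spanned by $H=\partial_s+H^j\partial_{\zeta_j}$, and the following hold.
\begin{itemize}
\item[(i)] $\omega_s\approx\gamma|_{X_s}$, and $H^j\in\cS^*(\sigma^2|s|^{-1}R^{-2})$. The function $h\in\cS^*(1)$ extends to a positive H\"older function on $D$.
\item[(ii)] $\av c=0$, and $c\in\cS^*(|s|^{-2}\sigma^{2+\delta}R^{-\delta})$ for every $\delta\in(0,2)$.
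\item[(iii)] The solution of $\Delta_s\rho_2=-c$, $\av{\rho_2}=0$, lies in $\cS^*(|s|^{-2}\sigma^{2+\delta}R^{-\delta'})$ for all $\delta,\delta'\in(0,2)$.
\item[(iv)] $\int_{X_s}R^{-2}g^2\,\Omega_s\lesssim\int_{X_s}(|\nabla g|_\gamma^2+g^2)\,\Omega_s$ for smooth $g$.
\item[(v)] $\rho=\hat\rho+v+k(s)$, where $\hat\rho$ extends $\rho_0$, $\phi_0+\hat\rho\in\cS(R^2)$ near $\Sigma$, $|v|\lesssim\sigma^2$, and $k$ is bounded with $|k_{s\bar s}|\lesssim\sigma^2|s|^{-2}$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: reference metrics.} Using a partition of unity subordinate to standard charts, extend $\rho_0$ to a smooth function $\hat\rho$ on $U\setminus\Sigma$ with $\phi_0+\hat\rho\in\cS(R^2)$ near $\Sigma$. Put $\hat\omega=\omega_0+\dd\hat\rho$. On $X_0$ we have $\hat\omega\approx\gamma$. Also $\hat\omega^m/\Omega_0$ is a constant $1/h_0$, because its logarithm is bounded and pluriharmonic on the regular part of the compact normal space $X_0$. Hence on $X_s$
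$$\hat\omega^m/\Omega_s=1/h_0+O((\sigma/R)^d),$$
and $\hat\omega|_{X_s}\approx\gamma$ on $\{R\ge L_0\sigma\}$ for some $L_0$.

Let $\vartheta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $L_2\gg L_1\gg L_0$,
$$\hat\omega_s=\hat\omega|_{X_s}+L_1\sigma\,\dd\big(R\,\vartheta(R/(L_2\sigma))\big)$$
is a K\"ahler metric $\approx\gamma$ on $X_s$. Its curvature is $\lesssim R^{-2}\lesssim\sigma^{-2}$, and the added potential is $O(\sigma^2)$. Put $\delta_1=\min\{1,d-2\}$. Since $\hat\omega_s$ and $\omega_s$ have the same volume, $h(s)=h_0+O(\sigma^{2+\delta_1})$, and
$$\Phi:=\omega_s^m/\hat\omega_s^m-1=O((\sigma/R)^{2+\delta_1}).$$

On $X_s\cap\cN$ we have $\Delta_{\hat\omega_s}\log R\gtrsim R^{-2}$, as $m\ge2$. Multiplying by $g^2$ and integrating by parts gives
$$\int_{X_s} R^{-2}g^2\lesssim\int_{X_s}|\nabla g|^2+\int_{X_s\setminus\cN}g^2,$$
which proves (iv). The sets $X_s\setminus\cN$ are connected and vary smoothly up to $s=0$, so they satisfy a uniform Poincar\'e inequality. Summing the Sobolev inequalities of the standard charts, we conclude that $\|g\|_{2m/(m-1)}\lesssim\|\nabla g\|_2$ whenever $g$ vanishes on half of the volume of $X_s$.

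\emph{Step 2: the $C^0$ estimate.} We use De Giorgi iteration. Write $\omega_s=\hat\omega_s+\dd v_1$, where $0$ is a median of $v_1$. For $\lambda\ge0$ put $g=(v_1-\lambda)_+$ and $\mathsf m(\lambda)=\mathrm{Vol}\{v_1>\lambda\}$. Integrating $g(\hat\omega_s^m-\omega_s^m)$ by parts gives $\int|\nabla g|^2\lesssim\int g|\Phi|$. Choose $p<m$ close to $m$. Then $\|\Phi\|_p\lesssim\sigma^{2m/p}$ and $\|\Phi\|_\infty\lesssim1$. The Sobolev and H\"older inequalities give, for $\lambda'>\lambda$,
$$(\lambda'-\lambda)\,\mathsf m(\lambda')\lesssim\mathsf m(\lambda)^{1+\frac1m}\min\{1,(\sigma^{2m}/\mathsf m(\lambda))^{1/p}\}.$$
So an increase of $\lambda$ by $C2^{-j/m}\min\{1,(2^j\sigma^{2m})^{1/p}\}$ improves the bound $\mathsf m\le2^{-j}$ to $\mathsf m\le2^{-j-1}$. As $p<m$, these increments have sum $\lesssim\sigma^2$. The same argument applies to $-v_1$, so $|v_1|\lesssim\sigma^2$.

The Chern-Lu inequality \cite{Y} gives $\Delta_s\log\tr_{\omega_s}\hat\omega_s\ge-C\sigma^{-2}\tr_{\omega_s}\hat\omega_s$. The maximum principle, applied to $\log\tr_{\omega_s}\hat\omega_s-C'\sigma^{-2}v_1$, yields $\omega_s\gtrsim\hat\omega_s$. Comparing volume forms, we get $\omega_s\approx\gamma$. Now write $\omega_s=\hat\omega|_{X_s}+\dd v$ with $\av v=0$. Then $|v|\lesssim\sigma^2$, and the Evans-Krylov and Schauder estimates give $|\partial_\zeta^\beta v|\lesssim R^2$. The function $v$ is smooth for $s\ne0$ by the implicit function theorem.

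\emph{Step 3: a linear estimate.} The metrics $\omega_s$ are Ricci-flat, with fixed volume and bounded diameter. So their Green functions are $O(\mathrm{dist}^{2-2m})$ \cite{LY}. For $\delta\in(0,2)$ we have
$$\int_{X_s}\mathrm{dist}(p,\cdot)^{2-2m}R^{-2-\delta}\lesssim R(p)^{-\delta}.$$
To see this, treat separately the regions $\mathrm{dist}(p,\cdot)\le R(p)/C$, $R\ge CR(p)$, and the rest, and use that $R$ is Lipschitz. With the Schauder estimates we obtain
\begin{equation}\label{green}
\Delta_sg=F-\av F,\quad|\partial_\zeta^\beta F|\lesssim R^{-2-\delta}\ \ \forall\beta\quad\Longrightarrow\quad|\partial_\zeta^\beta(g-\av g)|\lesssim R^{-\delta}\ \ \forall\beta.
\end{equation}

\emph{Step 4: derivatives in $s$.} The $\gamma$-orthogonal lifts of the two real coordinate fields of $D$ differ from the coordinate fields of a standard chart by vertical fields with coefficients in $\cS(R^{-d})$. Let $Z$ be a product of $j\ge1$ such lifts. We claim that
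\begin{equation}\label{Zv}
|\partial_\zeta^\beta Zv|\lesssim|s|^{-j}\sigma^{2}(\sigma/R)^{\delta_1},\qquad|Z\log h|\lesssim|s|^{-j}\sigma^{2+\delta_1}.
\end{equation}
We argue by induction on $j$. Applying $Z$ to the logarithm of $(\hat\omega+\dd v)^m=\Omega_s/h$ gives $\Delta_s(Zv)=F-Z\log h$. Each term of $F$ is of one of two kinds. In the first kind a lift falls on $\hat\omega$ or on $\Omega_s$, or a commutator appears, and this produces a factor $R^{-d}$. The second kind contains at least two factors $R^{-2}\partial_\zeta^2Z'v$, where $Z'$ has length between $1$ and $j-1$. In both cases
$$|\partial_\zeta^\beta F|\lesssim|s|^{-j}(\sigma/R)^{2+\delta_1}.$$
Averaging gives $Z\log h=\av F$. Differentiating $\int_{X_s}v\,\Omega_s=0$ gives $|\av{Zv}|\lesssim|s|^{-j}\sigma^{2+\delta_1}$. Now \eqref{green} proves \eqref{Zv}.

It follows that the components of $\hat\omega+\dd v$ satisfy
$$g_{j\bar k}\in\cS^*(R^2),\qquad g_{s\bar k}\in\cS^*(\sigma^2|s|^{-1}),\qquad g_{s\bar s}\in\cS^*(\sigma^2|s|^{-2}).$$
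With $H^j=-g^{j\bar k}g_{s\bar k}$ this proves (i). The commutator of a lift with $\Delta_s$ has coefficients in $\cS^*(|s|^{-1}R^{-2})$. So the same induction upgrades \eqref{green} to
\begin{equation}\label{green2}
\Delta_sg=F-\av F,\quad\av g=0,\quad F\in\cS^*(|s|^pR^{-2-\delta})\quad\Longrightarrow\quad g\in\cS^*(|s|^pR^{-\delta}).
\end{equation}

\emph{Step 5.} Let $c_1=g_{s\bar s}-g^{j\bar k}g_{s\bar k}g_{j\bar s}$, and let $\mathcal A=\bar\partial H|_{X_s}$. Computing in coordinates which are normal on the fiber, with $g_{s\bar k}=0$ at the given point, one finds Schumacher's identity \cite{Sch}
$$\Delta_sc_1=\partial_s\partial_{\bar s}\log\det(g_{j\bar k})-|\mathcal A|^2=-(\log h)_{s\bar s}-|\mathcal A|^2.$$
Here $|\mathcal A|^2\in\cS^*(|s|^{-2}(\sigma/R)^4)$. Hence \eqref{green2} gives (ii) for $c=c_1-\av{c_1}$, and then (iii). Finally $|\av{c_1}|\lesssim\sigma^2|s|^{-2}$ lies in $L^p(D)$ for some $p>1$. So its Newtonian potential provides a bounded $k$ with $k_{s\bar s}=-\av{c_1}$. We take $\rho=\hat\rho+v+k$.
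\end{proof}

\subsection{An approximate solution}
The flow may approach its limit more slowly than $r_t^2$. For this reason we compare it with a flow on the disc which takes its boundary values from $\vp$.

\begin{lem}\label{base}
For large $t$ there is a bounded function $b$ on $D$ such that $q=b_{s\bar s}$ and $y=\dot b+b$ satisfy $q=he^y$, with the following properties.
\begin{itemize}
\item[(i)] $C_0^{-1}\le q\le C_0$, with $C_0$ independent of $s_0$. Moreover $|\dot y|\le\frac12$, $y_{s\bar s}=(1+\dot y)q$ and $|y_s|\lesssim1$. The functions $q$ and $\dot y$ are uniformly H\"older in $(s,t)$ on smaller discs.
\item[(ii)] $|\vp-b-\e^2\rho|\lesssim\e^\mu$ on $\partial U$, for every $\mu<4$.
\end{itemize}
\end{lem}

\begin{proof}
We first work over a fixed annulus around $\partial D$. By (K2), $\vp-\av\vp$ is $O(\e^2)$ and is bounded in every $C^k(\omega_0)$. By interpolation it is $O(\e^{2-\eta})$ in $C^2(\omega_0)$ for every $\eta>0$. Let $\omega_F=\omega|_{X_s}$. Expanding the determinant in a product chart, we get
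$$\omega^n=nQ\,|ds|^2\wedge\omega_F^m,\qquad Q=\av\vp_{s\bar s}+O(\e^{2-2\eta})\approx1.$$
By \eqref{ric} and (K2), $\dot\vp+\vp$ oscillates by $O(\e^2)$ on each fiber. So \eqref{ma} gives $(\e^{-2}\omega_F)^m=(1+O(\e^{2-2\eta}))\omega_s^m$, where the constant factor is fixed by the volume. Since $\e^{-2}\omega_F=\omega_s+\dd(\e^{-2}\vp-\rho)$, the iteration in Step 2 above shows that $\vp-\e^2\rho$ oscillates by $O(\e^{4-2\eta})$ on each fiber. For (ii) it is therefore enough to arrange $b=\av{\vp-\e^2\rho}$ on $\partial D$.

Put $g=\av{\vp-\e^2\rho}-\vp_\infty$ on $\partial D$. By \eqref{ric} and (K2), the functions $g$, $\dot g$ and $\partial_t(\dot g+g)$ tend to zero, and $\dot g+g$ is bounded in $C^{1,1/2}(\partial D)$. Take $T_0$ large. Multiply $g$ by a cutoff in time which vanishes near $T_0$ and equals $1$ after $T_0+1$. Let $\Delta_\infty=(he^{\vp_\infty})^{-1}\partial_s\partial_{\bar s}$, and solve
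$$e^{y'}\dot y'=\Delta_\infty y'+1-e^{y'},\qquad y'(T_0)=0,\qquad y'|_{\partial D}=\dot g+g.$$
The maximum principle gives $|y'|\le1$. So the equation is uniformly parabolic with H\"older coefficients, and has a classical solution for all time \cite{LSU}. The function $z=\dot y'$ solves $\dot z=e^{-y'}\Delta_\infty z-z-z^2$, so the bound $|z|\le\frac12$ is preserved.

Define $b'$ by $\dot b'+b'=y'$ and $b'(T_0)=0$. Then $(\partial_t+1)(\Delta_\infty b'+1-e^{y'})=0$, and hence $1+\Delta_\infty b'=e^{y'}$. Also $b'=g$ on $\partial D$. Take $b=\vp_\infty+b'$. The remaining claims of (i) follow from the elliptic gradient estimate for $y$ and the Krylov-Safonov estimate for $z$.
\end{proof}

We now fix $s_0$ so small that $24C_0s_0^2\le1$. Consider on $U\setminus X_0$ the Hermitian metrics
$$\omega'=q|ds|^2+\e^2\omega^v,\qquad\bar\omega=|ds|^2+\e^2\gamma.$$
We have $\omega'^n=\e^{2m}e^y\Omega$. For $\delta\in(0,2)$ put
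$$E_0=\e^2|s|^{-2}\sigma^2(\sigma/R)^\delta,\qquad E=E_0\min\{1,\e^2|s|^{-2}\}.$$
In a standard chart $\gamma\approx R^2|d\zeta|^2+R^{2-2d}|ds|^2$ and $\omega^v\approx R^2\sum|d\zeta_j-H^jds|^2$. So Lemma \ref{fiber}(i) gives
\begin{equation}\label{compare}
\omega'+E_0|ds|^2\approx\bar\omega+E_0|ds|^2,
\end{equation}
with constants independent of $\delta$. In particular $C_1^{-1}\omega'\le\bar\omega\le C_1\omega'$ on $\{E_0\le1\}$, with $C_1$ independent of $\delta$.

Fix $\delta$ slightly larger than $\frac2{d-1}$, and put
$$\kappa=\frac{2+\delta}d,\qquad a=\delta-\kappa>0,\qquad\e^\mu=r_t^2R_t^{a/2}.$$
We take $\delta$ so close to $\frac2{d-1}$ that $\delta<2$, $a\le\min\{1,C_1^{-2}\}$ and $\mu<4$. This is possible since $d>2$. Note that $\kappa<2$, $\e^{2+\delta}=r_t^{2+a}$ and $\e^{2+\kappa}=r_t^2R_t^a$. With $\vartheta$ as in Step 1, define
$$\tilde\vp=b+\e^2\rho+\psi,\qquad\psi=\e^4\big(1-\vartheta(|s|/\e)\big)\rho_2/q,$$
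and write $\e^2\omega_0+\dd\tilde\vp=\omega'+\Xi$.

\begin{lem}\label{error}
For $|s|\le\e$ we have $(\partial_t+1)\tilde\vp=y$ and $\Xi=\e^2c|ds|^2$, with $\e^2|c|\lesssim E_0$. For $|s|\ge\e$ we have $|\psi|\lesssim\e^{2+\kappa}$ and
$$|\tr_{\omega'}\Xi|+|\Xi|^2_{\omega'}+|(\partial_t+1)\tilde\vp-y|\lesssim E.$$
\end{lem}

\begin{proof}
The first assertion is clear, since $(\partial_t+1)\e^2=0$. Let $|s|\ge\e$. Choose $\delta',\delta_0\in(0,2)$ with $\delta'\le\delta$ and $\delta_0-\delta'\ge\max\{\delta,1\}$. Put
$$\mathsf w=\e^4|s|^{-2}\sigma^{2+\delta_0}R^{-\delta'}\lesssim\min\{|s|^2E,\ \e^{2+\kappa}\}.$$
By Lemmas \ref{fiber} and \ref{base}, $|\psi|+|\dot\psi|\lesssim\mathsf w$. Moreover, with respect to $\omega'$, the horizontal, mixed and vertical parts of $\dd\psi$ are bounded by constant multiples of
$$\mathsf w|s|^{-2},\qquad\mathsf w(|s|\e R)^{-1},\qquad\mathsf w(\e R)^{-2}.$$
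Since $\e R\le|s|$, we get $|\Xi|^2\lesssim E_0^2+\mathsf w^2(\e R)^{-4}\lesssim E$. The vertical trace of $\dd\psi$ is $-(1-\vartheta)\e^2c/q$. Therefore $\tr_{\omega'}\Xi=\vartheta\e^2c/q+O(E)$. This is $O(E)$, because $E_0\le4E$ where $\vartheta\neq0$.
\end{proof}

\subsection{Barriers}
For constants $K,A,M,\eta$ to be chosen, put
$$r=Kr_t,\qquad x=\e R,\qquad\ell=\e\sigma,\qquad\varrho^2=|s|^2+x^2+r^2,\qquad\theta=(r/\varrho)^{2+a}.$$
We take $t$ so large that $r\le\e/2$. Define
\begin{gather*}
F_1=\ell^2(r^\delta+\ell^\delta)\varrho^{-\delta},\qquad F_2=Gx^{2-\delta},\qquad G=r_t^{2+a}\varrho^{\kappa-2}(1+\varrho^2/\e^2)^{-1},\\
F_3=r^{2+a}\varrho^{-a},\qquad F_4=r^{2+a}\int_D\frac{\log(2s_0/|s-s'|)}{(|s'|+\e)^{2+a}}\,|ds'|^2,\qquad F_5=\e^\mu(2-|s|^2/s_0^2),
\end{gather*}
and
$$B=\eta(F_3+C_2F_4)-A(F_1+F_2)+MF_5.$$
The term $F_1$ handles the error $\Xi$ close to $X_0$, and $F_2$ handles it farther away. The term $F_3$ absorbs the new errors which these two create.

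\begin{lem}\label{barrier}
The constants can be chosen, together with $M_0$ and $\eta_0>0$, so that the following holds for $M\ge M_0$ and all large $t$ with $M\e^\mu\le\eta_0$. Put $\vp^\pm=\tilde\vp\pm B$ and $\omega^\pm=\e^2\omega_0+\dd\vp^\pm$. Then on $U\setminus X_0$ we have $\omega^-\gtrsim\bar\omega$ and
$$(\partial_t+1)\vp^-<\log\frac{(\omega^-)^n}{\e^{2m}\Omega},\qquad(\partial_t+1)\vp^+>\log\frac{(\omega^+)^n}{\e^{2m}\Omega}\quad\text{wherever }\omega^+>0.$$
Moreover $M\e^\mu\le B\le C_M\,r_t^2(1+R/R_t)^{-a/2}$. The lower bound on $t$ does not depend on $M$.
\end{lem}

\begin{proof}
In this proof $C$ and $c_0>0$ denote constants independent of $K,A,M,\eta$.

\emph{Sizes.} We have $\ell=r_t^{1-1/d}|s|^{1/d}\le K^{-1/2}r(\varrho/r)^{1/d}$. This gives $F_1+F_2\le3K^{-1}F_3$. Also $F_3\le\e^2\theta+r^{2+a}\e^{-a}$, $F_4\le Ct\,r^{2+a}\e^{-a}$, and $|\dot F_i|\le CF_i$. If $K\ge3A/\eta$, we obtain the stated bounds on $B$, and for large $t$
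\begin{equation}\label{time}
B+|\dot B|\le C\e^2\theta+(C_K+6M)\e^\mu.
\end{equation}

\emph{Hessians.} With respect to $\bar\omega$, each power $G'$ of $\varrho$, and also $G'=G$, satisfies $|\partial G'|\le CG'/\varrho$ and $|\partial\bar\partial G'|\le CG'/\varrho^2$. The function $F_1$ is a sum of two terms of the form $|s|^pG'$ with $p>0$. Applying the Cauchy-Schwarz inequality to the cross terms, we get
\begin{equation}\label{F1}
\dd F_1\ge c_0F_1|s|^{-2}|ds|^2-CK^{-1}\theta\bar\omega.
\end{equation}
On $\cN$ we have $\dd x^{2-\delta}\ge c_0x^{-\delta}\e^2\gamma$, and in the same way
\begin{equation}\label{F2}
\dd F_2\ge c_0Gx^{-\delta}\e^2\gamma-CK^{-1}\theta\bar\omega.
\end{equation}
Outside $\cN$ we have $x\approx\e$ and $Gx^{-\delta}\le CK^{-1}\theta$, so \eqref{F2} holds there as well.

On $\cN$ we have $\dd\varrho^2=\bar\omega$. The rank one form $\Pi=4\sqrt{-1}\partial\varrho\wedge\bar\partial\varrho$ satisfies $\Pi\le\bar\omega$, and
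$$-\dd F_3=\tfrac a2\,\theta\,\big(\bar\omega-\Pi-\tfrac a2\Pi\big).$$
Where $E_0\le1$, the $\omega'$-trace of the bracket is at least $m/C_1-aC_1/2\ge1/C_1$. Next, $-\dd F_4$ is a positive multiple of $r^{2+a}(|s|+\e)^{-2-a}|ds|^2$. The coefficient here is at most $C\theta$ everywhere, and is comparable to $\theta$ outside $\cN$. So we can fix $C_2$ such that
$$|\dd(F_3+C_2F_4)|_{\bar\omega}\le C\theta,\qquad-\tr_{\omega'}\dd(F_3+C_2F_4)\ge c_0\theta\quad\text{on }\{E_0\le1\}.$$
Altogether, $\Theta=-\dd B$ satisfies
\begin{equation}\label{Theta}
\Theta\ge c_0A\big(F_1|s|^{-2}|ds|^2+Gx^{-\delta}\e^2\gamma\big)+\Theta_0,
\end{equation}
where
$$\Theta_0=-\eta\dd(F_3+C_2F_4)-CAK^{-1}\theta\bar\omega+M\e^\mu s_0^{-2}|ds|^2.$$

We choose $A$ large, then $\eta$ small, then $K$ large, and finally $\eta_0$ small and $M_0$ large. Then $\Theta_0\ge-C\eta\bar\omega$ everywhere. On $\{E_0\le1\}$, with traces and norms taken with respect to $\omega'$, we have $|\Theta_0|\le\frac14$ and
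\begin{equation}\label{Theta0}
\tr\Theta_0-2|\Theta_0|^2\ge\tfrac12c_0\eta\theta+\frac{M\e^\mu}{2C_0s_0^2}>B+|\dot B|,
\end{equation}
by \eqref{time} and the choice of $s_0$. Note that $\omega^-=\omega'+(\Xi+\Theta)$ and $\omega^+=\omega'-(-\Xi+\Theta)$. There are three cases.

\emph{Case 1: $|s|\ge x+r$.} Here $\varrho\approx|s|$, so $Gx^{-\delta}\approx E$. Also $E_0\le C(\ell/|s|)^2\le C/K\le1$. By \eqref{Theta},
$$\pm\Xi+\Theta\ge N_\pm:=\pm\Xi+c_0AE\e^2\gamma+\Theta_0.$$
Lemma \ref{error} and \eqref{Theta0} show that, for $A$ and then $K$ large,
\begin{equation}\label{N}
|N_\pm|\le\tfrac12,\qquad\tr N_\pm-|N_\pm|^2>B+|\dot B|+|(\partial_t+1)\tilde\vp-y|.
\end{equation}
Thus $\omega^-\ge\frac12\omega'$ and $\log((\omega^-)^n/\omega'^n)\ge\tr N_+-|N_+|^2$. Wherever $\omega^+>0$, concavity gives $\log((\omega^+)^n/\omega'^n)\le-\tr N_-$. Since $\omega'^n=\e^{2m}e^y\Omega$, the required inequalities follow.

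In the other two cases $|s|\le x+r\le\e$. So $\Xi=\e^2c|ds|^2$ and $(\partial_t+1)\tilde\vp=y$. Moreover $\varrho\le2(x+r)$ and $\ell\le Cx$, which give
$$F_1|s|^{-2}\ge c_0(\ell/|s|)^2(\ell/x)^\delta=c_0E_0.$$
Hence, for $A$ large,
\begin{equation}\label{horizontal}
\pm\Xi+\Theta\ge5C_0E_0|ds|^2+\Theta_0.
\end{equation}

\emph{Case 2: $|s|\le x+r$ and $E_0\le1$.} Then \eqref{N} holds with $N_\pm=\Theta_0$, and we conclude as before.

\emph{Case 3: $|s|\le x+r$ and $E_0>1$.} By \eqref{compare} and \eqref{horizontal}, $\pm\Xi+\Theta\ge4qE_0|ds|^2-C\eta\,\omega'$. Therefore $\omega^+$ is negative on $H$, and there is nothing to prove for $\vp^+$. On the other hand $\omega^-\gtrsim\omega'+E_0|ds|^2\gtrsim\bar\omega$ and $(\omega^-)^n\ge2\omega'^n$. Since $B+|\dot B|<\log2$, the inequality for $\vp^-$ follows.
\end{proof}

\begin{lem}\label{C0}
For large $t$, the function $u=\vp-b-\e^2\rho$ satisfies
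$$|u|\lesssim r_t^2(1+R/R_t)^{-a/2}\quad\text{on }U\setminus X_0.$$
\end{lem}

\begin{proof}
By Lemma \ref{base}(ii) we may assume $|\vp-\tilde\vp|\le M_0\e^\mu$ on $\partial U$. The functions $\vp$ and $\vp^\pm$ are bounded. The function $\log(|s|/s_0)\le0$ is pluriharmonic on $U\setminus X_0$ and tends to $-\infty$ along $X_0$. Adding small multiples of it, we can apply the comparison principle to \eqref{ma} on $U\setminus X_0$. Also, adding a constant multiple of $e^{-t}$ to $\vp^\pm$ does not affect the inequalities of Lemma \ref{barrier}.

First take $M=M_0$. We get $|\vp-\tilde\vp|\le B+Ce^{-t}$, which tends to zero uniformly. Then choose a large $T$ at which $|\vp-\tilde\vp|\le\eta_0$, and take $M=\eta_0\e(T)^{-\mu}$. The comparison principle now gives $\vp^-\le\vp\le\vp^+$ for $t\ge T$. Since $|\psi|\lesssim r_t^2R_t^a$, the lemma follows. We keep this value of $M$ from now on.
\end{proof}

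\subsection{Proof of Theorem \ref{local}}
\begin{proof}[Proof of (1) and of the upper bound in (2)]
We begin with the geometry of $\om$. Since $w_i>1$, we have $\gamma_t\lesssim\gamma$, and so $\om\lesssim\bar\omega$. On $\cN$,
$$\om^n\approx\e^{2n}R_*^{2-2d}\big(1+\e^{-2}|dP|^2_{\gamma_t}\big)\Omega.$$
Here $|dP|_{\gamma_t}\approx R_*^{d-1}$ for $R\ge R_t$, and $|dP|_{\gamma_t}\lesssim R_t^{d-1}=\e$ for $R\le R_t$. Hence $\om^n\approx\e^{2m}\Omega$ on $U$.

Around each point $p$ there is a holomorphic chart of fixed size in which $(\e R_*(p))^{-2}\om$ is uniformly equivalent to the Euclidean metric, with all derivatives bounded. For $R(p)\le3R_t$ this holds because $r_t^{-2}\delta_{R_t}^*\om$ is the fixed complete metric
\begin{equation}\label{modinf}
|dP|^2+\sum\vartheta_0(R)^{2-2w_i}|dz_i|^2.
\end{equation}
For $R_0=R(p)\ge2R_t$ we have $\e R_0\le R_0^d$, and we replace the first coordinate of a standard chart by $(s-s(p))/(\e R_0)$. We call these \emph{model charts}. In particular, the Chern curvature of $\om$ is $O(r_t^{-2})$. Also $|\partial_t\om|_{\om}\lesssim1$.

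The parabolic Chern-Lu inequality therefore gives
$$(\partial_t-\Delta)\log\tr_\omega\om\le Cr_t^{-2}\tr_\omega\om+C.$$
The function $r_t^{-2}(\vp-\vp^-)$ is bounded, and so are $\dot\vp$ and $\partial_t\vp^-$. Since $\omega^-\gtrsim\om$,
$$(\partial_t-\Delta)\big(r_t^{-2}(\vp-\vp^-)\big)\ge r_t^{-2}(\tr_\omega\omega^--C)\ge r_t^{-2}(C^{-1}\tr_\omega\om-C).$$
Apply the maximum principle on $U\setminus X_0$ to
$$\log\tr_\omega\om-A_1r_t^{-2}(\vp-\vp^-)+\eta'\log(|s|/s_0),$$
with $A_1$ large, using (K2) on $\partial U$. Letting $\eta'\to0$ gives $\tr_\omega\om\lesssim1$. By (K1), $\omega^n\approx\om^n$, and (1) follows.

Now apply (K3) in the model charts, on time intervals of length $(\e R_*)^2$. We find that $(\e R_*)^{-2}\omega$ has all derivatives bounded in these charts. In particular $|Rm|\lesssim(\e R_*)^{-2}$.
\end{proof}

\begin{proof}[Proof of (3)]
Put
$$W=\dot\vp+\vp-y=(\partial_t+1)u=\log(\omega^n/\omega'^n),\qquad\omega_b=q|ds|^2.$$
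The function $W$ is bounded. By \eqref{ric} and Lemma \ref{base}(i),
\begin{equation}\label{W}
(\partial_t-\Delta)W=S:=(1+\dot y)(\tr_\omega\omega_b-1).
\end{equation}
We will prove that
\begin{equation}\label{claim}
|W|\lesssim r_t^2\quad\text{on }\{|s|\le3s_0/4\}.
\end{equation}
This suffices. Indeed, $S$ has bounded H\"older norm in the parabolically rescaled model charts, and $r_t\le\e R_*$. So the Schauder estimate gives $|\dd W|_\omega\lesssim1$ on $\{|s|\le s_0/2\}$, and there $Ric=-\dd W-(1+\dot y)\omega_b$ is bounded. The rest of $U$ is covered by (K2).

\emph{Step 1: the heat kernel.} Fix $(p,t_0)$. Let $d\nu_\tau=\cK\,\omega^n$ be the conjugate heat kernel measure on $X$ based at $(p,t_0)$, taken at time $t_0-\tau$. Thus $\nu_\tau(X)=1$ and $\partial_t(\cK\omega^n)=-(\Delta\cK)\omega^n$. For $\tau\le1$ we claim that
\begin{equation}\label{kernel}
\int_X\frac{|\nabla\cK|^2}{\cK}\,\omega^n\lesssim\frac1\tau,\qquad\int_{\tau/2}^{\tau}\int_X\frac{|\nabla^2\cK|^2}{\cK}\,\omega^n\,d\tau'\lesssim\frac1\tau.
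\end{equation}
To see this, pass to the unnormalized Ricci flow in the Riemannian convention, which changes times and metrics by bounded factors. Write $\cK=(4\pi\tau)^{-n}e^{-F}$. Let $\mathcal W(\tau)$ be Perelman's entropy and $\mathsf N(\tau)$ the pointed Nash entropy. By \cite{P} and \cite[Section 5]{Ba},
\begin{gather*}
\mathcal W-\mathsf N=\tau\mathsf N'=\tau\int(|\nabla F|^2+Scal)\,d\nu_\tau-n\le0,\\
\mathcal W'=-2\tau\int\Big|Ric+\nabla^2F-\frac g{2\tau}\Big|^2d\nu_\tau.
\end{gather*}
As $Scal$ is bounded, this gives the first inequality in \eqref{kernel}. It also gives $|\tau\mathsf N'|\lesssim1$, and hence $\mathcal W(\tau/2)-\mathcal W(\tau)\lesssim1$. The evolution equation of the bounded scalar curvature gives $\iint|Ric|^2d\nu\,d\tau\lesssim1$. Therefore $\int_{\tau/2}^\tau\int|\nabla^2F|^2d\nu\,d\tau'\lesssim1/\tau$. An integration by parts gives $\int|\nabla F|^4d\nu\lesssim\int|\nabla^2F|^2d\nu$, and \eqref{kernel} follows.

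By (1), $\omega_F=\omega|_{X_s}\lesssim\e^2\gamma$. Apply Lemma \ref{fiber}(iv) to $\sqrt{\cK}$ on each fiber and integrate over $D$. With \eqref{kernel} we get $\int_U(\e R)^{-2}d\nu_\tau\lesssim\tau^{-1}+\e^{-2}$. Lemma \ref{C0} and H\"older's inequality then give
\begin{equation}\label{uL2}
\Big(\int_Uu^2\,d\nu_\tau\Big)^{1/2}\lesssim r_t^2\big(r_t^2/\tau+R_t^2\big)^{a/4}.
\end{equation}

\emph{Step 2: the source is a divergence along the fibers.} We have
$$S\omega^n=(1+\dot y)\big[(n\omega_b\wedge\omega^m-\omega'^n)+(e^{-W}-1)\omega^n\big].$$
Since $\omega_F=\e^2\omega_s+\dd u$ on $X_s$,
$$n\omega_b\wedge\omega^m-\omega'^n=n\omega_b\wedge\dd u\wedge\sum_{j=0}^{m-1}\omega_F^j\wedge(\e^2\omega_s)^{m-1-j}.$$
The sum is closed on each fiber, and $\dot y$ is constant there. So we can integrate by parts twice on each smooth fiber. We also use $\omega_F\lesssim\e^2\omega_s$ and $\omega'^n\approx\omega^n$. For every function $0\le\chi(s)\le1$ supported in $D$, we obtain
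\begin{equation}\label{source}
\Big|\int\chi S\,d\nu_\tau\Big|\lesssim\int_U|u|\,|\nabla^2\cK|\,\omega^n+\sup_{\operatorname{supp}\chi}|W|.
\end{equation}

\emph{Step 3: duality.} Let $L=\frac12(s_0-|s(p)|)$, and put $\tau_0=(\lambda L)^2$ for a small $\lambda>0$. Let $\chi$ be a standard cutoff which is supported in $\{|s-s(p)|\le L\}$ and equals $1$ on $\{|s-s(p)|\le L/2\}$. Let $W_0$ be the supremum of $|W|$ over $\operatorname{supp}\chi\times[t_0-\tau_0,t_0]$. For $\tau_1\le\tau_0$,
\begin{align*}
W(p,t_0)=\int\chi W\,d\nu_{\tau_1}&+\int_0^{\tau_1}\!\!\int\chi S\,d\nu_\tau\,d\tau\\
&+\int_0^{\tau_1}\!\!\int W\big(\cK\Delta\chi+2\operatorname{Re}\langle\partial\chi,\partial\cK\rangle\big)\omega^n\,d\tau.
\end{align*}
We average this identity in $\tau_1$, against a standard smooth probability density supported in $(\tau_0/2,\tau_0)$.

In the first term write $W=(\partial_t+1)u$ and integrate by parts in time. By Lemma \ref{C0} and \eqref{kernel}, the result is $O(r_t^2/\tau_0)$.

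In the second term, the times $\tau\le r_t^2$ contribute $O(r_t^2)$, as $S$ is bounded. Divide the other times into $O(t)$ dyadic intervals $[\tau_j/2,\tau_j]$. By \eqref{source}, the Cauchy-Schwarz inequality, \eqref{kernel} and \eqref{uL2}, these contribute at most
$$Cr_t^2\sum_j\big(r_t^2/\tau_j+R_t^2\big)^{a/4}+C\tau_0W_0\lesssim r_t^2+\lambda^2W_0.$$

The third term is supported in $\mathcal O=\{|s-s(p)|\ge L/2\}$. Since $|ds|_\omega\lesssim1$, a cutoff in $s$ at scale $L$ has Laplacian $O(L^{-2})$. Integrating such a cutoff against $\nu_\tau$ gives $\nu_\tau(\mathcal O)\lesssim\tau/L^2$. By \eqref{kernel}, the third term is at most
$$CW_0\int_0^{\tau_0}\Big(L^{-2}\nu_\tau(\mathcal O)+L^{-1}\big(\nu_\tau(\mathcal O)/\tau\big)^{1/2}\Big)d\tau\lesssim\lambda^2W_0.$$

We have proved
$$|W(p,t_0)|\le Cr_{t_0}^2(\lambda L)^{-2}+C\lambda^2W_0,$$
with $C$ independent of $p$, $t_0$ and $\lambda$. Fix a large $T$, and let $\mathfrak M$ be the supremum of $(s_0-|s|)^2r_t^{-2}|W|$ over $U\times[T,T']$. It is finite, and the last inequality gives $\mathfrak M\le C_T+C\lambda^{-2}+C\lambda^2\mathfrak M$. For small $\lambda$ this bounds $\mathfrak M$ independently of $T'$, which proves \eqref{claim}.
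\end{proof}

\begin{proof}[Proof of (4) and of the lower bound in (2)]
By the derivative bounds in the model charts, a subsequence of $r_{t_i}^{-2}\delta_{R_{t_i}}^*\omega(t_i)$ converges smoothly to a K\"ahler metric $\omega_\infty$ on $\mathbb C^n$. It is uniformly equivalent to \eqref{modinf}, hence complete, and it is Ricci-flat by (3).

If $\omega_\infty$ were flat, $(\mathbb C^n,\omega_\infty)$ would be holomorphically isometric to Euclidean space. The holomorphic function $P$ has bounded gradient, so it would be affine in the flat coordinates. This is impossible, since $P$ is nonconstant and $dP(0)=0$. So $\omega_\infty$ is not flat. The sequence $t_i$ was arbitrary, so the lower bound in (2) follows.

It remains to find the tangent cone. We may assume $q(0,t_i)\to q_0>0$. Let $L_j\to\infty$. By a diagonal argument, the blow-downs $L_j^{-2}\omega_\infty$ are approximated by $(\e R_j)^{-2}\omega(t)$ at suitable times $t=t_{i(j)}$, where $R_j=L_jR_t\to0$. Consider the regions on which $R\approx R_j$ and $|s|\lesssim\e R_j$. There $(\sigma/R)^d\lesssim L_j^{1-d}\to0$. In model charts, these regions converge to open subsets of $\mathbb C\times(\mathcal C\setminus0)$.

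By Lemma \ref{fiber}(v),
$$\omega=\omega_b+\e^2\hat\omega+\e^2k_{s\bar s}|ds|^2+\dd(\e^2v+u).$$
Here $|\e^2v+u|\lesssim\e^2\sigma^2+r_t^2=o(\e^2R_j^2)$. The mass of $\e^2k_{s\bar s}$ on $\{|s|\lesssim\e R_j\}$ is also $o(\e^2R_j^2)$. So the last two terms tend weakly to zero after rescaling. By Lemma \ref{base}(i) and Definition \ref{conical}(c), the first two converge to $q_0|ds|^2+\omega_{\mathcal C}$. The derivative bounds make the convergence of $\omega$ smooth.

For small $\lambda$, over the same range of $s$, the set $X_s\cap\{R\le\lambda R_j\}$ has rescaled diameter $O(\lambda)$ by (1). So any tangent cone of $\omega_\infty$ contains $\mathbb C\times(\mathcal C\setminus0)$ as a dense open set, locally isometrically, and the complement is a Lipschitz image of $\mathbb C$. In a non-collapsed Ricci limit space, a closed set of Hausdorff codimension greater than one can be avoided by almost minimizing curves \cite[Section 3]{CC}. The tangent cone is therefore the metric completion $\mathbb C\times\mathcal C$.

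Theorem \ref{local} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{local} to each singular fiber, and note that $r_t^{-2}=e^{\frac d{d-1}t}$. On the rest of $X$, (K2) bounds the Ricci curvature, and (K2) and (K3) give $|Rm|\lesssim e^t$. On bounded time intervals the upper bounds are trivial. The lower bound holds there too, since $X$ carries no flat K\"ahler metric.
\end{proof}

\begin{rem}
(i) A conical fiber has canonical singularities, so its characteristic index in the sense of \cite{Z2} is $(1,1)$. By Proposition \ref{examples}, the blowup speed is therefore not determined by the characteristic index. It is determined here by the minimal exponent $\alpha$, which refines the log-canonical threshold $\min\{1,\alpha\}$.

(ii) For the unnormalized flow $\partial_\tau\omega=-Ric(\omega)$, Theorem \ref{main} says that $|Ric|\le C/\tau$, while $\sup_X|Rm|\approx\tau^{\frac{\alpha-1}{n-\alpha}}$ tends to infinity. For nodal fibers the exponent is $\frac{n-2}n$.

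(iii) Our argument does not cover fibers which are not conical, fibers whose critical points have different degrees, or higher Kodaira dimension. In particular it says nothing about the torus fibrations considered in \cite{Z2}.
\end{rem}

It remains to verify the examples.

\begin{proof}[Proof of Proposition \ref{examples}]
In case (1), $X_0$ is a K\"ahler orbifold, and its Ricci-flat metric is a smooth orbifold metric. Each singularity is a flat cone $\mathbb C^2/\Gamma=\{P=0\}$. The weights are the degrees of the basic invariants of $\Gamma$, and $d=2h$.

In case (2) we use the theorem of Hein and Sun \cite[Theorem 1.4]{HS}, after passing to the \'etale cover of $U$ which trivializes $K_X$. It applies to a smoothable polarized Calabi-Yau variety of dimension at least three whose singularities are strongly regular Calabi-Yau cones, which is the case here. It states that near each singular point, after a biholomorphism, the singular Ricci-flat metric equals $\omega_{\mathcal C}+O(r_{\mathcal C}^\nu)$ with all derivatives. Here $w_i=\frac{n-1}{n-k}$ and $d=kw_i$.

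In both cases it remains to normalize the coordinates and the potential. The isomorphism of germs extends to coordinates $z'$ on $X$, in which $s=gP(z')$ with $g$ a unit. In the coordinates $z_i=g^{w_i/d}z_i'$ we have $s=P(z)$. On $\mathcal C$ this change only rescales $\omega_{\mathcal C}$, up to a relative error $O(r_{\mathcal C})$.

Now $\phi_0+\rho_0-r_{\mathcal C}^2$ is bounded, and its complex Hessian is $O(r_{\mathcal C}^\nu)$ with all derivatives. By separation of variables \cite[Section 2.1]{HS}, after decreasing $\nu$ it is a finite sum of homogeneous harmonic functions of degree at most $2$, plus $O(r_{\mathcal C}^{2+\nu})$. The decay of the Hessian forces these harmonic functions to be pluriharmonic. The link has finite fundamental group and $\mathcal C$ is normal, so they are real parts of holomorphic functions on $\mathbb C^n$. Subtracting them from $\phi_0$ gives Definition \ref{conical}(c).
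\end{proof}

\end{document}
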